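\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\pf}{\noindent{\bf Proof} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\bf\Large Density asymptotics for triple reactions\\[.3cm]
of random walks on the line}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent{\bf Abstract}
\medskip

We determine the decay of the density $\rho(t)$ of a system of random walks on $\Z$ with diffusion constant $D$, started from a Poisson configuration, in which three particles at the same site react and $m\in\{1,2,3\}$ of them disappear. The line is the critical dimension for this reaction. For every initial density and every reaction rate, finite or infinite, we prove that
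$$\sqrt{Dt}\,\rho(t)=\Big(\frac{\sqrt3}{4\pi m}\log t\Big)^{1/2}+\frac{9\sqrt{2\pi}\,(5-m)}{128}+o(1).$$
This confirms the logarithmic correction and the two universal constants predicted by renormalization group calculations. The proof treats the collision time of three walks as an occupation time in a critical dimension.

\section{Introduction}

Systems of random walks that disappear on meeting have long been studied in probability and in chemical kinetics. For instantaneous reactions between two particles of one species, duality with the voter model gives the decay of the density in every dimension \cite{A,BG}. Van den Berg and Kesten \cite{BK} replaced duality by an approximate rate equation and a variance estimate. Their approach was carried to the plane in \cite{LTZ}, and Stephenson \cite{St} applied it in high dimensions to reactions that require three or more particles. For a reaction of $k$ particles the critical dimension is expected to be $2/(k-1)$ \cite{KMOR}. So for $k\ge3$ there is exactly one lattice case in which the classical rate equation should give the wrong order of decay, namely $k=3$ on $\Z$. That case is the subject of this paper.

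The system is the following. At time $0$ the sites of $\Z$ carry independent Poisson numbers of particles with mean $\nu>0$. Each particle jumps to each of its two neighbors at rate $D>0$. Each unordered triple of particles at the same site reacts at rate $\lambda\in(0,\infty]$, and then $m$ of its members are removed, where $m\in\{1,2,3\}$ is fixed. The value $\lambda=\infty$ means that reactions are instantaneous. The cases $m=3,2,1$ are usually written $3A\to\emptyset$, $3A\to A$, $3A\to2A$. Let $\eta_t(x)$ be the number of particles at $x$ at time $t$. The problem is to find the asymptotics of
$$\rho(t)=\E\eta_t(0).$$

The rate equation $\rho'=-c\rho^3$ gives the order $t^{-1/2}$. Simulations and heuristic arguments suggest instead the order $(\log t/t)^{1/2}$ \cite{bA,Kr}. Lee \cite{L} predicted a universal amplitude by the renormalization group (see also \cite{THV}). The simulations did not match the predicted amplitudes, and Vollmayr-Lee and Gildner \cite{VG} attributed this to a second universal term of order $t^{-1/2}$. We prove both predictions. We know of no earlier proof even of the order of $\rho(t)$. We also identify the local law of the configuration and its variance on the diffusive scale.

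Our method has features in common with the treatment of occupation times of independent particles by Bojdecki, Gorostiza and Talarczyk \cite{BGT}. They express a functional of the system through the occupation time of one particle, compute the leading term, and use moments of all orders for uniform control. In their critical case $d=\alpha$, the mean occupation time up to $T$ is a multiple of $\log T$, and it is spread evenly over the variable $\log s/\log T$ \cite[Section 3.3]{BGT}. The relative position of three walks on $\Z$ is a planar walk, so their collision time is an occupation time of this critical kind. Nearly all of it is therefore collected within a time $T/(\log T)^A$ after the first collision. This lets us replace the event that a triple reacts by its normalized collision time, with a relative error close to $1/\log T$. Such accuracy is enough for two terms of $\rho(t)$.

Some further work is needed because the particles interact. We have no duality, monotonicity or correlation inequality at our disposal, there is no small parameter at time $0$, and a diffusion length contains only about $\sqrt{\log t}$ particles. In particular we must exclude large empty regions.

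Several ideas come from earlier work. The relation between hitting probabilities and occupation times is classical (see \cite{DK,ET}). Reactions are compared with collisions of free paths in \cite{BK} and in the theory of kinetic limits \cite{HR,Sz}. Lower bounds obtained by following the effect of added particles appear in \cite{BL,CRS}. The centered correlation functions of Section 3.7 are a version of the $v$-functions of \cite{DP}, and the last computation there corresponds to the one-loop calculation of \cite{VG}.

We write $p_t$ for the transition function of one walk and $P_tf=p_t*f$. On functions of several variables $P_t$ acts in each variable. For $I\subset\R$, $\eta_t(I)$ is the number of particles in $I$. The $L^p$ norm of a random variable is $\|\cdot\|_p$. Positive constants $c,C,\ldots$ may depend on $\nu,\lambda,D$ and on fixed indices and exponents.

Section 2 contains the results and Section 3 the proofs. The system is constructed in the Appendix.

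\section{Results}

Throughout, $\nu,D\in(0,\infty)$, $\lambda\in(0,\infty]$ and $m\in\{1,2,3\}$ are arbitrary. Put
\begin{equation}\label{u}
u(t)=\Big(\frac{\sqrt3\,\log t}{4\pi mDt}\Big)^{1/2},\qquad t\ge3.
\end{equation}

\begin{theorem}\label{main}
For every $\varepsilon>0$, as $t\to\infty$,
$$\rho(t)=u(t)+\frac{9\sqrt{2\pi}\,(5-m)}{128\sqrt{Dt}}+O\big(t^{-1/2}(\log t)^{-1/2+\varepsilon}\big).$$
\end{theorem}

\begin{remark}{\rm
(a) Neither of the two terms depends on $\nu$ or $\lambda$.

(b) A change of the unit of time alters the first term by an amount of order $(t\log t)^{-1/2}$. So the exponent $1/2$ in the error cannot be improved for all values of the parameters.

(c) At $t=10^8$ the second term is still more than a third of the first.}
\end{remark}

On the scale of the distance between particles the configuration becomes Poisson. On the diffusive scale its variance is smaller than the Poisson one.

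\begin{theorem}\label{structure}
{\rm(a)} As $t\to\infty$, the point measure $\sum_x\eta_t(x)\delta_{\rho(t)x}$ converges in law to a Poisson point measure on $\R$ with intensity $1$.

{\rm(b)} For $f\in C^1(\R)$ with compact support, and $\widehat f(k)=\int e^{ikx}f(x)dx$,
$$\lim_{t\to\infty}\frac{{\rm Var}\sum_x\eta_t(x)f(x/\sqrt{2Dt})}{\rho(t)\sqrt{2Dt}}
=\frac1{2\pi}\int_\R|\widehat f(k)|^2\Big(1-\frac{5-m}2\int_0^1z^{3/2}e^{-(1-z)k^2}dz\Big)dk.$$
\end{theorem}

The factor in parentheses increases from $m/5$ at $k=0$ to $1$ as $|k|\to\infty$.

The theorems rest on three propositions. For $x\in\Z^n$, let $\rho_n(t;x)$ be the expected number of ordered $n$-tuples of distinct particles located at $x_1,\ldots,x_n$ at time $t$. We begin with an upper bound.

\begin{proposition}\label{upper}
For every $n$ there is $C$ such that $\rho_n(t;x)\le Cu(t)^n$ for all $t\ge3$ and $x\in\Z^n$.
\end{proposition}

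The next statement excludes large regions of low density.

\begin{proposition}\label{void}
For all $\delta,M>0$, the probability that at time $t$ fewer than $(\log t)^{1/2-\delta}$ particles lie within distance $(\log t)^\delta\sqrt t$ of the origin is $O((\log t)^{-M})$.
\end{proposition}

The third is a law of large numbers. Since $\E P_s\eta_t(0)=\rho(t)$, it already gives $\rho(t)\sim u(t)$.

\begin{proposition}\label{lln}
For every $p\ge1$, all large $t$ and all $s\ge t(\log t)^{-1/6}$,
$$\|P_s\eta_t(0)-u(t)\|_p\le Cu(t)(\log t)^{-1/200}.$$
\end{proposition}

\section{Proofs}

\subsection{General scheme}

By a change of the unit of time we take $D=1/2$. We use without comment the local limit theorem, the fact that $p_s(x)$ decreases in $|x|$, and the standard bounds
$$p_s(x)\le\frac{C}{\sqrt s}e^{-|x|/\sqrt s},\qquad\sum_x|p_s(x+1)-p_s(x)|\le\frac C{\sqrt s},\qquad\sum_x|\partial_sp_s(x)|\le\frac Cs,\qquad s\ge1.$$
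The maximal displacement of a walk up to time $s\ge1$, divided by $\sqrt s$, has bounded exponential moments of every order.

Give each particle a {\it free path}, which is a walk defined for all times. Give each triple $a$ a Poisson clock of rate $\lambda$ and a uniformly chosen subset $a^*$ of $m$ members. All these objects are independent. A {\it contact} of $a$ is a time at which its three free paths are at the same site and, if $\lambda<\infty$, its clock rings. If all members of $a$ are alive at a contact, then $a^*$ is removed. We reveal $a^*$ only when $a$ reacts. Given the history up to time $t$, the future increments and clocks of the living particles, and the sets $a^*$ of their triples, are independent and have their original laws.

We compare the system with the free paths of the particles alive at the start of a time window. The comparison uses three facts about triples of these particles. Every reaction is a contact. A triple with a contact loses at least one member. A triple with a contact reacts, unless it intersects another triple with a contact.

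We fix a large time $T$ and put
$$N=\sqrt{\log T},\qquad g=\frac{\log T}{2\pi\sqrt3},\qquad\kappa=\frac m{6g},\qquad\bar u(t)=(2\kappa t)^{-1/2}.$$
Thus $\bar u'=-\kappa\bar u^3$, and $\bar u(T)=u(T)$ has order $N/\sqrt T$. A time $t$ is {\it admissible} if $TN^{-A}\le t\le TN^A$ for a constant $A$, on which other constants may depend. For such $t$,
\begin{equation}\label{ubar}
\bar u(t)/u(t)=1+O(N^{-2}\log N).
\end{equation}

An event is {\it negligible} if its probability is $O(N^{-M})$ for every $M$. For numbers, $X\lesssim Y$ means that $|X|\le C(\varepsilon)N^\varepsilon Y$ for every $\varepsilon>0$. For random $X$ it means that $\{|X|>N^\varepsilon Y\}$ is negligible for every $\varepsilon>0$. By Markov's inequality this holds if $\|X\|_p\lesssim Y$ for all $p$. Our bounds are uniform in positions and times, so we may take unions of $N^A$ negligible events.

After the estimates for free paths we prove Propositions \ref{upper} and \ref{void}. We then show that the smoothed configuration approximately solves $\partial_tV=\frac12\Delta V-\kappa V^3$. This equation forgets initial data that are not too small, which gives Proposition \ref{lln}. Finally we derive equations for the $\rho_n$ with relative error $\lesssim N^{-2}$, and we use Proposition \ref{lln} to truncate them.

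\subsection{Some properties of the collision time of three walks}

In this subsection the free paths start at time $0$ from arbitrary fixed sites. For a triple, let $L[a,b]$ be the time in $[a,b]$ during which its three paths coincide. If they start together, the mean of $L[0,s]$ is
$$G(s)=\int_0^s\sum_xp_v(x)^3dv=\frac{\log s}{2\pi\sqrt3}+O(1),\qquad s\ge1,$$
and its second moment is at most $2G(s)^2$ by the Markov property. For admissible $s$ we have $G(s)=g+O(\log N)$.

Let $\tau$ be the first contact in $[a,\infty)$. The strong Markov property at $\tau$ gives
\begin{equation}\label{hit}
\Pb(\tau\le a+s)\le\frac{\E L[a,a+2s]}{G(s)}.
\end{equation}
Since contacts occur at rate $\lambda$ while the paths coincide,
\begin{equation}\label{before}
\E L[a,\tau\wedge b]=\lambda^{-1}\Pb(\tau\le b).
\end{equation}
For $\lambda=\infty$ both sides vanish.

\begin{lemma}\label{two}
Let $s$ be large. A triple has a contact in $[s/2,s]$ with probability at most $C/\log s$. This probability is at least $c/\log s$ if the initial diameter of the triple is at most $\sqrt s$. Two distinct triples both have contacts in $[s/2,s]$ with probability at most $C/(\log s)^2$.
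\end{lemma}

\pf The three paths coincide at time $v$ with probability at most $C/v$, so the first bound follows from (\ref{hit}). If the diameter is at most $\sqrt s$, then by (\ref{before}) with $a=s/2$,
$$c\le\E L[s/2,s]\le(\lambda^{-1}+G(s))\Pb(\tau\le s).$$
Let $\tau',L'$ refer to a second triple. As in (\ref{hit}),
$$\Pb(\tau\le\tau'\le s)\le G(s)^{-1}\E\big(L'[\tau,2s];\tau\le s\big).$$
Condition on the history of the first triple up to $\tau$. The positions of the second triple at a time $v>\tau$ are then independent, and their laws have atoms at most $C(v-\tau)^{-1/2}$. One of these particles is outside the first triple, and its law has atoms at most $Cs^{-1/2}$. So the conditional mean of $L'[\tau,2s]$ is bounded. \eop

For the rest of this subsection $v_0<h$ are admissible. A triple is {\it active} if it has a contact in $[v_0,h]$. Part (b) below is where we use the logarithmic spreading of the collision time.

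\begin{lemma}\label{key}
{\rm(a)} For fixed $j$, any $j$ distinct triples are all active with probability $\lesssim N^{-2j}$.

{\rm(b)} Let $X_h\in\Z^3$ be the position of a triple at time $h$. Uniformly in $F:\Z^3\to[0,1]$,
$$\E\big(F(X_h);\ \mbox{the triple is active}\big)-g^{-1}\E\big(F(X_h)L[v_0,h]\big)\lesssim N^{-4}.$$
\end{lemma}

\pf (a) The case $j=1$ follows from (\ref{hit}). Put $\ell=\sqrt{v_0}N^{-2j}$. The paths of a triple with initial diameter greater than $\ell$ coincide at time $v$ with probability at most $Cv^{-1/2}\min(v^{-1/2},\ell^{-1})$. By (\ref{hit}), such a triple has a contact in $[0,h]$ with probability at most $CN^{-2}\log N$.

Let $\tau_a$ be the first contact of $a$ in $[v_0,\infty)$. A triple $b\ne a$ contains a particle whose path is independent of $\tau_a$ and of the other paths. Hence the probability that $\tau_a\le h$ and $b$ has diameter at most $\ell$ at time $\tau_a$ is at most $C\ell/\sqrt{v_0}=CN^{-2j}$. Outside these events the contact times of active triples are distinct. We sum over their possible orders and apply the strong Markov property at each of them. Every triple contributes a factor $CN^{-2}\log N$.

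(b) Let $\tau$ be the first contact in $[v_0,\infty)$, and put $r=v_0N^{-4}$, $r'=rN^{-8}$. By (\ref{before}) and (a), the collision time before $\tau$ contributes $\lesssim N^{-4}$. By (\ref{hit}), the event $h-r<\tau\le h$ has probability $O(N^{-4})$, and it contributes $O(N^{-4})$ to both terms.

On $\{\tau\le h-r\}$ condition on the history up to $\tau$, and write $\E'$ for the conditional mean. The martingale $P_{h-v}F(X_v)$, $\tau\le v\le\tau+r'$, has jumps of size at most $Cr^{-1/2}$, which occur at rate $3$. Its increment therefore has variance at most $Cr'/r$. By the Cauchy--Schwarz inequality,
$$\E'\big(F(X_h)L[\tau,\tau+r']\big)=G(r')\,\E'F(X_h)+O\big(G(r')N^{-4}\big).$$
Also $\E'L[\tau+r',h]\le G(h)-G(r')=O(\log N)$. Hence
$$\E'\big(F(X_h)L[\tau,h]\big)=g\,\E'F(X_h)+O(\log N).$$
We divide by $g$ and use $\Pb(\tau\le h)\lesssim N^{-2}$. \eop

\begin{lemma}\label{moments}
Let $\mathcal A$ be a finite family of triples, each intersecting at most $d\le3N^2$ others. For $a\in\mathcal A$, let $Z_a\in[0,1]$ be a function of the paths and the clock of $a$ and of $a^*$, which vanishes unless $a$ is active. Let $Q$ be the number of active triples in $\mathcal A$, and $Q'$ the number of ordered pairs of distinct intersecting active triples in $\mathcal A$. Then for every $p$,
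$$\Big\|\sum_a(Z_a-\E Z_a)\Big\|_p\lesssim1+\frac{|\mathcal A|^{1/2}}N,\qquad\|Q\|_p\lesssim1+\frac{|\mathcal A|}{N^2},\qquad\|Q'\|_p\lesssim1+\frac{|\mathcal A|d}{N^4}.$$
\end{lemma}

\pf Take $p$ even and expand the $p$-th power. By Lemma \ref{key}(a), a term involving $j$ distinct triples is $\lesssim N^{-2j}$. Split its triples into connected components, two triples being adjacent if they intersect. There are at most $C|\mathcal A|d^{j-1}$ connected sets of $j$ triples. So the sum over the choices of one component gives a factor at most $C|\mathcal A|N^{-2}$, and at most $C|\mathcal A|dN^{-4}$ if the component has two or more distinct triples.

In the centered sum, a term vanishes if the triple of one factor is disjoint from the triples of all other factors. Thus there are at most $p/2$ components, which proves the first bound. The second follows from it, since $\E Q\lesssim|\mathcal A|N^{-2}$. For $Q'$ there are at most $p$ components, each with at least two distinct triples. \eop

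\subsection{Proof of Proposition \ref{upper}}

Let $s$ be large, $r=\lfloor\sqrt s\rfloor$ and $n_0=\lfloor c_0\sqrt{\log s}\rfloor$. Divide $\Z$ into blocks of $r$ sites. At time $t$, divide the particles in each block into groups of size $n_0$ and a remainder of smaller size.

For one group, let $H$ be the number of its triples that have a contact in $[t+s/2,t+s]$ and intersect no other such triple of the group. These triples are disjoint, so the group loses at least $H$ particles. By Lemma \ref{two}, if $c_0$ is small, the conditional mean of $H$ is at least
$$\frac{cn_0^3}{\log s}-\frac{Cn_0^5}{(\log s)^2}\ge c_1n_0.$$

Let $w(x)=e^{-|x|/(Kr)}$ with $K\ge1$, and $M_t=\sum_xw(x)\eta_t(x)$. Suppose that particle $i$ starts in the block with left endpoint $b$ and moves by $\xi_i$. Its final weight is at most $w(b)(1+\zeta_i)$, where $\zeta_i=e^{(1+|\xi_i|/r)/K}-1$. We have $\E\zeta_i\le C/K$ and $\|\zeta_i\|_p\le C$. So the survivors of a group in this block have total weight at most
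$$Y=w(b)\Big(n_0-H+\sum_i\zeta_i\Big).$$
Fix $K$ so large that the conditional mean of $Y$ is at most $1-c_1/2$ times the initial weight of the group.

The variables $Y$ of different groups are conditionally independent, with conditional $L^p$ norms at most $Cn_0w(b)$. Let $p\ge2$. By the Marcinkiewicz--Zygmund inequality, their centered sum has conditional $L^p$ norm at most $C(n_0M_t)^{1/2}$. The remainders contribute at most $Cn_0$ in $L^p$. Therefore
\begin{align*}
\|M_{t+s}\|_p&\le(1-c_1/2)\|M_t\|_p+C(n_0\|M_t\|_p)^{1/2}+Cn_0\\
&\le(1-c_1/4)\|M_t\|_p+C\sqrt{\log s}.
\end{align*}

Put $\beta(t,r)=r^{-1}\|\eta_t([1,r])\|_p$. By translation invariance, $\|M_t\|_p$ is comparable to $r\beta(t,r)$, and $\beta(t,r')\le2\beta(t,r)$ for $r'\ge r$. Iterate the last display $j$ times with $s=t/j$, where $j$ is a large fixed integer. For $\beta_*(t)=\beta(t,\lfloor\sqrt{t/(2j)}\rfloor)$ and large $t$ we obtain
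$$\beta_*(2t)\le\tfrac14\beta_*(t)+Cu(t).$$
The system is dominated by the free Poisson system, so $\beta_*$ is bounded. Since $u(t)\le2u(2t)$, induction gives $\beta_*(t)\le Cu(t)$. Hence $\|P_t\eta_t(0)\|_p\le Cu(t)$. Ignoring the reactions in $(t,2t]$ we get
$$\rho_n(2t;x)\le\E\prod_{i=1}^nP_t\eta_t(x_i)\le Cu(t)^n.$$
For bounded times we use $\rho_n\le\nu^n$. \eop

We record three consequences. Let $3\le t\le NT$ and $1\le s\le t$, and let $I$ be an interval of at most $N^A\sqrt t$ sites.

\medskip\noindent
(E1) We have $\|\eta_t(I)\|_p\le C(1+u(t)|I|)$ and $\|P_s\eta_t(0)\|_p\le C(u(t)+s^{-1/2})$. If $t$ and $s$ are admissible, then $\sup_IP_s\eta_t\lesssim u(t)+s^{-1/2}$.

\medskip\noindent
(E2) Fix $\delta>0$. Outside a negligible event, every particle alive at $t$ whose free path visits $I$ during $[t,t+s]$ stays, during that window, within $N^\delta\sqrt s$ of its position at time $t$.

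\medskip\noindent
(E3) The probability that some triple alive at $t$, with a member in $I$, has a contact in $[t,t+s]$ is at most $Cu(t)^3|I|s$.

\medskip
For (E1), pass from factorial to ordinary moments and sum over blocks of length $\sqrt s$. This bounds in every $L^p$ the supremum of $P_s\eta_t$ over one block. For (E2), the expected number of exceptional particles is at most $Cu(t)(|I|+\sqrt s)e^{-N^\delta}$. For (E3), use (\ref{hit}). The sum of $\E L[0,2s]$ over the starting points of two members of a triple is $2s$.

\subsection{Proof of Proposition \ref{void}}

We first find enough particles at an earlier admissible time.

\begin{lemma}\label{seed}
Let $M>0$ and $t_0=TN^{-4M-34}$. Then $\Pb\big(\eta_{t_0}([-\sqrt T,\sqrt T])<N\big)=O(N^{-M})$.
\end{lemma}

\pf Put $k=\lceil N^{2M+2}\rceil$ and $\ell=N^{13}\sqrt{t_0}$. The interval $[-\sqrt T,\sqrt T]$ contains $\lceil N\rceil$ disjoint intervals of length $3k\ell$. It is enough to show that such an interval $I$ is empty at time $t_0$ with probability $O(N^{-M-1})$.

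Suppose that $m\le2$. Follow a particle initially closest to the center of $I$. Whenever the particle being followed is removed, switch to a survivor of that reaction. The resulting path is a simple random walk, and Chebyshev's inequality gives the bound.

Now let $m=3$. Add one particle at a site $z$ at time $0$, keeping all other paths and clocks. The law of the new system has density $n_z/\nu$ with respect to the original law, where $n_z$ is the Poisson number of particles placed at $z$. By the Cauchy--Schwarz inequality, negligible events remain negligible. We claim that, outside a negligible event, the two systems agree at time $t_0$ outside $[z-\ell,z+\ell]$.

Call a site a {\it barrier} for a time window if it is not visited during the window by the free path of any particle that is alive at its start in either system. Particles on opposite sides of a barrier do not interact during the window. Use windows of length $1$ up to time $\lceil N^{10}\rceil$, and windows $[v,v+vN^{-10}]$ afterwards. At most $3N^{12}$ windows cover $[0,t_0]$. For a window starting at $v$, let $r_v=\lceil\max(N^5,\sqrt v)\rceil$. We check that a given interval of $r_v$ sites contains a barrier, outside a negligible event.

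For a unit window, choose in the interval $\lfloor N^2\rfloor$ sites at mutual distances at least $N^2$, and consider all free paths. The event that a path with displacement greater than $N^2/3$ visits one of these sites is negligible. The other paths visit at most one of them each. By the Poisson property, they miss the different sites independently, each with probability at least $c$.

For a later window, (E1) and (E2) show that at most $N^2$ paths of each system visit the interval, and that each path visits at most $3N^{-4}\sqrt v$ sites. Together they visit fewer than $r_v$ sites.

For each window, partition $\Z$ into intervals of $r_v$ sites and apply this to those within distance $N^{13}r_v$ of $z$. The region of disagreement then grows by at most $2r_v$ on each side during the window. Since $r_v$ is nondecreasing, its radius stays below $6N^{12}r_v$. This proves the claim.

Between two barriers the number of particles is conserved modulo $3$. So the difference between the numbers of particles of the two systems in the region of disagreement stays equal to $1$ modulo $3$. In particular it never vanishes.

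Choose sites $z_1,\ldots,z_k$ such that the intervals $[z_j-\ell,z_j+\ell]$ are disjoint and lie in $I$. Let $B_j$ be the event that at time $t_0$ the interval $I$ is nonempty and all its particles are within $\ell$ of $z_j$. These events are disjoint. If $I$ is empty in the original system, then $B_j$ occurs in the system with a particle added at $z_j$, outside a negligible event. Hence
$$k\big(\Pb(\eta_{t_0}(I)=0)-O(N^{-M-1})\big)\le\sum_j\nu^{-1}\E(n_{z_j};B_j)\le C\sum_j\Pb(B_j)^{1/2}\le C\sqrt k.$$
This is the required bound. \eop

We now carry the lower bound from $t_0$ to $T$. Fix $0<\delta<1/20$. Let $t_j=t_0(1+\theta)^j$, $0\le j\le J$, where $t_J=T$ and $\theta$ is between $N^{-6\delta}$ and $2N^{-6\delta}$. Then $J\le CN^{6\delta}\log N$. Put
$$\ell_j=N^\delta\sqrt{\theta t_j},\qquad r_0=\sqrt T,\qquad r_{j+1}=r_j+3\ell_j,\qquad n=\lceil N^{1-4\delta}\rceil.$$
Summing a geometric series gives $r_J\le CN^{4\delta}\sqrt T$. By (E1)--(E3), if $v_0=TN^{-A}$ with $A$ large enough, the following statements hold for all $j<J$ outside an event of probability $O(N^{-M})$. They concern the region $[-2r_J,2r_J]$.
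\begin{itemize}
\item At time $t_j$, every subinterval of length $4\ell_j$ has at most $N^{1-\delta}$ particles.
\item Particles alive at $t_j$ whose paths visit the region during $[t_j,t_{j+1}]$ move at most $\ell_j$ in that window.
\item No triple alive at $t_j$ with a member in the region has a contact in $[t_j,t_j+v_0]$.
\end{itemize}

Let $k_j=\eta_{t_j}([-r_j,r_j])$. We apply Lemma \ref{moments} conditionally on the history up to $t_j$, distinguishing two cases. All conclusions hold outside a further negligible event.

Suppose first that $[-r_j-2\ell_j,r_j+2\ell_j]$ contains at most $2n$ particles, and let $\mathcal A$ be the family of all their triples. Every reaction of a particle counted in $k_j$ comes from an active triple in $\mathcal A$. Since $Q\lesssim n^3N^{-2}$, we get $k_{j+1}\ge k_j-nN^{-7\delta}$.

Otherwise choose $2n$ particles in that interval. Let $\mathcal A$ consist of the triples of diameter at most $2\ell_j$ that contain a chosen particle. Then $|\mathcal A|\le2nN^{2-2\delta}$, and $d\le3N^2$. Hence $Q\lesssim nN^{-2\delta}$. At least $n$ chosen particles survive, and $k_{j+1}\ge n$.

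By Lemma \ref{seed} we may assume $k_0\ge n$. Thus $k_J\ge n(1-JN^{-7\delta})\ge n/2$ with probability $1-O(N^{-M})$. Since $\delta$ is arbitrarily small, the proposition follows. \eop

\subsection{Proof of Proposition \ref{lln}}

In this subsection $u=u(T)$. Take $N^{-1/5}\le\gamma\le2N^{-1/5}$ and put
$$h=\gamma T,\qquad\sigma=\gamma^2T,\qquad V_t=P_\sigma\eta_t.$$
The flow of $a'=-\kappa a^3$ on $[0,\infty)$ is
$$\Phi_s(a)=a(1+2\kappa sa^2)^{-1/2}.$$
It is increasing, concave and $1$-Lipschitz in $a$, and bounded by $\bar u(s)$. For $f:\Z\to[0,\infty)$ define
$$\Gamma f=\frac1{h-\sigma}\int_0^{h-\sigma}P_{h-v}\Phi_h(P_vf)\,dv.$$
Jensen's inequality gives $\Phi_s(P_vf)\ge P_v\Phi_s(f)$. Together with monotonicity and the Lipschitz bound, this yields
\begin{equation}\label{Gamma}
|\Gamma f-\Gamma f'|\le P_h|f-f'|,\qquad P_{kh}\Phi_{kh}(f)\le\Gamma^kf\le\bar u(kh),\quad k\ge1.
\end{equation}

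\begin{lemma}\label{step}
For $T\le t\le NT/2$ and every $p$, $\ \|V_{t+h}(0)-\Gamma V_t(0)\|_p\lesssim\gamma^{3/2}u$.
\end{lemma}

\pf By (E1), both terms have $L^{2p}$ norm at most $Cu$. So we may discard events of probability $O(N^{-M})$, with $M$ large depending on $p$.

Fix a small $\delta>0$ and let $\ell=N^\delta\sqrt h$. Let $S_0$ and $S$ be the sets of particles that are within distance $\ell$ and $5\ell$ of the origin at time $t$. By (E1) we may assume
$$n:=|S|\le N^{1+2\delta}\gamma^{1/2}\le N.$$
By (E2) and (E3) we may also assume that paths visiting $[-5\ell,5\ell]$ during $[t,t+h]$ move at most $\ell$, and that no triple meeting $S$ has a contact in $[t,t+v_0]$. Here $v_0<\sigma$ is a suitably small admissible time.

Let $X_i$ be the position at time $t+h$ of the free path of a particle $i$ alive at $t$. Put
$$Y_i=p_\sigma(X_i),\qquad Z_a=\one\{a\mbox{ is active}\}\sum_{i\in a^*}Y_i.$$
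These variables are at most $C\sigma^{-1/2}\le Cu/(N\gamma)$. The sum of the $Y_i$ over $i\notin S_0$ has mean at most $Cue^{-cN^\delta}$. So it is smaller than $uN^{-10}$ outside a negligible event, and the same is true of its conditional mean.

A triple with a contact that meets $S_0$ lies in $S$, and so does every triple with a contact that intersects it. Therefore, with $Q'$ defined for the family of all triples in $S$,
$$V_{t+h}(0)=\sum_{i\in S}Y_i-\sum_{a\subset S}Z_a+O(\sigma^{-1/2}Q'+uN^{-8}).$$
Replace the two sums by their conditional means given the history up to $t$. For the first we use independence, and for the second Lemma \ref{moments}. Then evaluate the mean of each $Z_a$ by Lemma \ref{key}(b). The total error, including the term with $Q'$, is
$$\lesssim\sigma^{-1/2}\big(1+\sqrt n+n^5N^{-4}\big)\le CN^{10\delta}\gamma^{3/2}u.$$

Let $f_v=P_v(\eta_t\one_{[-5\ell,5\ell]})$. Thus $f_v(y)=\sum_{i\in S}p_v(y-z_i)$, where $z_i$ are the positions at time $t$. Let $f_v^{(3)}$ be the part of $f_v^3$ in which the three indices are distinct. The expression that remains is
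\begin{equation}\label{mean}
f_{\sigma+h}(0)-\kappa\int_{v_0}^hP_{\sigma+h-v}f_v^{(3)}(0)\,dv.
\end{equation}
Indeed, each triple contributes $m/g$ times its weighted mean collision time, and it appears six times in $f_v^{(3)}$.

For $v_0\le v\le\sigma$ the integrand is at most $f_{\sigma+h}(0)\sup f_v^2$. By (E1), applied to dyadic blocks and times, this is $\lesssim u(u^2+1/v)$ simultaneously for all such $v$. This range therefore contributes $\lesssim\gamma^2u$ to (\ref{mean}). For $v\ge\sigma$ we have $\|f_v(y)\|_p\le Cu$ for all $p$, and
$$0\le f_v^3-f_v^{(3)}\le C\sigma^{-1/2}f_v^2.$$
So replacing $f_v^{(3)}$ by $f_v^3$ costs $\lesssim u/N$. We are left with
$$\frac1{h-\sigma}\int_\sigma^hP_{\sigma+h-v}\big(f_v-\kappa(h-\sigma)f_v^3\big)(0)\,dv.$$
Since $a-\kappa(h-\sigma)a^3=\Phi_h(a)+O(\kappa\sigma a^3+\kappa^2h^2a^5)$, this equals $\Gamma f_\sigma(0)$ up to $\lesssim\gamma^2u$. By (\ref{Gamma}), $|\Gamma V_t(0)-\Gamma f_\sigma(0)|$ is at most the conditional mean of $\sum_{i\notin S}Y_i$. As $\delta$ is arbitrary, the lemma follows. \eop

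Let $\delta=1/200$. Given a large $t$, define $T$ by $t=TN^{10\delta}$, and choose $\gamma$ so that $k=(t-T)/h$ is an integer. Put $W_j=\Gamma^jV_T$. By (\ref{Gamma}) and translation invariance, the errors of Lemma \ref{step} add up in $L^p$:
\begin{equation}\label{acc}
\|V_t(0)-W_k(0)\|_p\lesssim k\gamma^{3/2}u\le CN^{15\delta-1/10}\bar u(t)=CN^{-1/40}\bar u(t).
\end{equation}

Write $k=k_1+k_2$ with $k_1=\lceil N^{2\delta}/\gamma\rceil$, and let $I=[-2N^\delta\sqrt T,2N^\delta\sqrt T]$. By Proposition \ref{void} and (E1), outside a negligible event,
$$\sum_{x\in I}V_T(x)\ge\tfrac12N^{1-\delta},\qquad\sup_IV_T\le N^\delta u.$$
On $I$ we then have $\Phi_{k_1h}(V_T)\ge cN^{-2\delta}V_T$ and $p_{k_1h}\ge cN^{-\delta}T^{-1/2}$. Hence (\ref{Gamma}) gives $W_{k_1}(0)\ge cN^{-4\delta}u$. Since $\bar u(k_2h)$ has order $N^{-5\delta}u$,
$$\Phi_{k_2h}(W_{k_1}(0))\ge(1-CN^{-2\delta})\bar u(k_2h)$$
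outside a negligible event. Using (\ref{Gamma}) and translation invariance once more,
$$\|\bar u(k_2h)-W_k(0)\|_p\le\|\bar u(k_2h)-\Phi_{k_2h}(W_{k_1}(0))\|_p\le CN^{-2\delta}\bar u(k_2h).$$
Now $k_2h/t=1+O(N^{-8\delta})$. With (\ref{acc}) and (\ref{ubar}) we obtain $\|V_t(0)-u(t)\|_p\le CN^{-1/100}u(t)$. Finally, the times $s$ in the proposition exceed $\sigma$, and applying $P_{s-\sigma}$ does not increase the norm. \eop

\subsection{Equations for the correlation functions}

Put $R_0=1$ and
$$R_n(t)=P_{t/(\log t)^4}\,\rho_n(t),\qquad n\ge1.$$

Fix $x\in\Z^n$ and admissible $s,r,h$. Give an ordered $n$-tuple of distinct particles alive at time $s$ the {\it weight} $\prod_jp_r(x_j-X_j)$, where $X_j$ are the positions of their free paths at time $s+h$. Then
\begin{equation}\label{loss}
P_{r+h}\rho_n(s)(x)-P_r\rho_n(s+h)(x)
\end{equation}
is the expected total weight of the tuples that lose a member during $(s,s+h]$.

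Let $k\in\{1,2,3\}$ and fix a subinterval of $[s,s+h]$ of admissible length $v$. Count each tuple once for every triple alive at $s$ that shares exactly $k$ particles with it and has a contact in this subinterval. The expected total weight is at most
\begin{equation}\label{weight}
CN^{-2}u(s)^{n+3-k}\int_r^{r+2v}a^{-(k-1)/2}da.
\end{equation}
To see this, bound the initial correlation function of the $n+3-k$ particles by Proposition \ref{upper}. Counting measure is reversible, so we may reverse time. The members of the tuple become independent walks from $x_1,\ldots,x_n$, observed after time $r$. The other particles start from counting measure. At reversed time $a$, the total measure of the event that the triple is at one site is at most $Ca^{-(k-1)/2}$. Now (\ref{hit}) gives (\ref{weight}).

\begin{lemma}\label{reg}
Let $t,v,v'$ be admissible. If $v,v',|t-t'|\le tN^{-6}$ and $\max_i|x_i-x_i'|\le\sqrt tN^{-3}$, then
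$$P_v\rho_n(t)(x)-P_{v'}\rho_n(t')(x')\lesssim N^{-2}u(t)^n.$$
\end{lemma}

\pf Let $s=t-tN^{-2}$, so that $u(s)^2(t-s)\le C$. By (\ref{loss}) and (\ref{weight}), the two terms differ from $P_{v+t-s}\rho_n(s)(x)$ and $P_{v'+t'-s}\rho_n(s)(x')$ by $\lesssim N^{-2}u(t)^n$. The kernels in the latter expressions differ by $O(N^{-2})$ in total variation. We conclude by Proposition \ref{upper}. \eop

From now on $\sigma=TN^{-11}$. For $y\in\Z^n$ define
$$U_n(s;y)=\sum_iR_{n+2}(s;y,y_i,y_i),\qquad K_n(s;y)=\sum_{i<j}\one\{y_i=y_j\}R_{n+1}(s;y,y_i).$$

\begin{lemma}\label{hier}
For fixed $n$, uniformly on $\Z^n$ and for $TN^{-2}\le t\le T$,
$$R_n(T)-P_{T-t}R_n(t)+\kappa\int_t^T\Big(P_{T-s}U_n(s)+(5-m)P_{\sigma+T-s}K_n(s)\Big)ds\lesssim N^{-2}u(t)^n.$$
\end{lemma}

\pf Let $h=\sigma N^{-30}$ and $v_0=hN^{-4}$. By Lemma \ref{reg} and Proposition \ref{upper} we may assume that $(T-t)/h$ is an integer. We will sum (\ref{loss}) over $s=t,t+h,\ldots,T-h$, with $r=\sigma+T-s-h$. The sum telescopes to $P_{\sigma+T-t}\rho_n(t)-P_\sigma\rho_n(T)$. Write $u=u(s)$, and call an error in one term {\it acceptable} if it is
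$$\lesssim N^{-2}u^nh\big(s^{-1}+r^{-1}\big).$$
Acceptable errors sum to $\lesssim N^{-2}u(t)^n$.

In (\ref{loss}), replace the indicator that the tuple loses a member by the number of triples $a$ with a contact in the window for which $a^*$ meets the tuple. The difference is at most the number of ordered pairs of distinct triples with contacts, such that the first meets the tuple and the second meets the tuple or the first.

To estimate these pairs, reverse time as for (\ref{weight}). In each connected component of the pair choose one member of the tuple. At least three other particles belong to the two triples. Given the increments of the paths, each of these must lie within a constant times the largest displacement from the chosen member of its component. Each possible position has weight at most $C\sigma^{-1/2}$, because $p_r$ and $u$ both satisfy this bound. So the error is at most
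$$Cu^n(h/\sigma)^{3/2}=Cu^nN^{-4}h/T,$$
which is acceptable.

By (\ref{weight}), the triples contained in the tuple give an acceptable error. So do the contacts in $[s,s+v_0]$. There remain the active triples that share $k=1$ or $k=2$ particles with the tuple.

For these we apply Lemma \ref{key}(b) to the product of the $k$ corresponding factors $p_r$, which is at most $Cr^{-k/2}$. The other members of the tuple move independently of the triple, and their weights sum to $1$ over their starting points. Fix $\delta>0$. It suffices to consider starting positions of the triple with diameter at most $N^\delta\sqrt h$ that lie within $N^\delta\sqrt r$ of one of the $x_j$. By the exponential tails of the walk, all other positions contribute at most $Cu^{n+3-k}hr^{-(k-1)/2}e^{-cN^\delta}$ to either side of the approximation. There are at most $CN^{3\delta}h\sqrt r$ retained positions. As $\delta$ is arbitrary, the error is
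\begin{equation}\label{err}
\lesssim u^{n+3-k}hN^{-4}r^{-(k-1)/2},
\end{equation}
which is acceptable.

We compute the main terms. For $k=1$, the set $a^*$ contains the given particle with probability $m/3$, and the two other particles are unordered. The coefficient is therefore $m/(6g)=\kappa$. For $k=2$, the set $a^*$ meets the given pair with probability $m(5-m)/6$, so the coefficient is $(5-m)\kappa$. By the Markov property of the free paths, (\ref{loss}) equals, up to an acceptable error,
\begin{align*}
\kappa\int_{v_0}^hP_{r+h-v}\Big[&\sum_i(P_v\rho_{n+2}(s))(y,y_i,y_i)\\
&+(5-m)\sum_{i<j}\one\{y_i=y_j\}(P_v\rho_{n+1}(s))(y,y_i)\Big](x)\,dv,
\end{align*}
where the outer semigroup acts on $y$.

By Lemma \ref{reg} we may replace $P_v\rho_l(s)$ by $R_l(s+v)$, and then extend the integral to $[0,h]$. Both errors satisfy (\ref{err}). The same lemma gives $P_\sigma U_n-U_n\lesssim N^{-2}u^{n+2}$. Since $r+h-v=\sigma+T-(s+v)$, summation produces the integral in the statement. A last use of Lemma \ref{reg} replaces $P_\sigma\rho_n$ by $R_n$ at the times $t$ and $T$. \eop

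\subsection{Proof of Theorem \ref{main}}

Introduce commuting symbols $\chi(x)$, $x\in\Z$, and put $\omega(x)=\chi(x)-1$. Define a linear functional on polynomials in these symbols, and the centered correlation functions, by
$$\langle\chi(x_1)\cdots\chi(x_n)\rangle_t=\frac{R_n(t;x)}{u(t)^n},\qquad w_n(t;x)=\langle\omega(x_1)\cdots\omega(x_n)\rangle_t.$$
Then $w_0=1$ and $w_1=\rho/u-1$. Each $w_n$ is bounded, by Proposition \ref{upper}. Put
\begin{align*}
\widetilde U_n(s;y)&=\sum_i\big(3w_{n+1}(s;y,y_i)+w_{n+2}(s;y,y_i,y_i)\big),\\
\widetilde K_n(s;y)&=\sum_{i<j}\one\{y_i=y_j\}\Big\langle(1+\omega(y_i))^3\prod_{l\ne i,j}\omega(y_l)\Big\rangle_s.
\end{align*}
We claim that for $n\ge1$ and $TN^{-2}\le t\le T$, up to a uniform error $\lesssim N^{-2}$,
\begin{equation}\label{w}
w_n(T)=\Big(\frac tT\Big)^nP_{T-t}w_n(t)-\int_t^T\Big(\frac sT\Big)^n\Big(P_{T-s}\widetilde U_n(s)+\frac{5-m}{\bar u(s)}P_{\sigma+T-s}\widetilde K_n(s)\Big)\frac{ds}{2s}.
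\end{equation}

By (\ref{ubar}), we may use $\bar u$ in place of $u$ to verify this. Fix $x\in\Z^n$. For $S\subset\{1,\ldots,n\}$, Lemma \ref{hier} says that $P_{T-s}R_{|S|}(s)(x_S)$ is within $\lesssim N^{-2}u(s)^{|S|}$ of an absolutely continuous function $\psi_S(s)$, whose derivative is $-\kappa$ times the integrand in that lemma. We differentiate
$$s^n\sum_S(-1)^{n-|S|}\bar u(s)^{-|S|}\psi_S(s),$$
using $\kappa\bar u(s)^2=1/(2s)$. The derivative of $\bar u^{-|S|}$ and the terms $U_{|S|}$ together replace one factor $\omega$ at a time by
$$\frac{\chi-\chi^3}{2s}=-\frac{2\omega+3\omega^2+\omega^3}{2s}.$$
The linear part cancels the derivative of $s^n$, and the rest gives $\widetilde U_n$. The terms $K_{|S|}$ replace one pair $\omega(y_i)\omega(y_j)$ at a time by $-(5-m)\kappa\bar u\,\one\{y_i=y_j\}\chi(y_i)^3$, which gives $\widetilde K_n$. The error in the derivative is $\lesssim s^{n-1}N^{-2}$. Integration proves (\ref{w}).

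Let $\alpha_n$ be the supremum of the numbers $\alpha\in[0,2]$ such that
$$\sup_x|w_n(t;x)|=O\big((\log t)^{-\alpha/2}\big).$$
Since $P_a\one\{y_i=y_j\}\le Ca^{-1/2}$ and
$$\int_0^T\Big(\frac sT\Big)^n\frac{ds}{s\,\bar u(s)\sqrt{T-s}}\le\frac CN,$$
the term with $\widetilde K_n$ in (\ref{w}) is $\lesssim N^{-1}\max_{n-2\le k\le n+1}N^{-\alpha_k}$. It is absent for $n=1$.

First use (\ref{w}) on the short window $t=T(1-N^{-1/4})$. Let $r=T-t+t/(\log t)^4$. Expand the sums over distinct particles that define $P_{T-t}R_k(t)$ by inclusion--exclusion. This writes $P_{T-t}w_n(t)(x)$ as a linear combination, over partitions of $\{1,\ldots,n\}$, of expectations of products with one factor for each block. A singleton $\{i\}$ gives the factor $P_r\eta_t(x_i)/u(t)-1$. By Proposition \ref{lln}, it is $O(N^{-1/100})$ in every $L^p$. A block $B$ of size $b\ge2$ gives
$$u(t)^{-b}\sum_z\eta_t(z)\prod_{i\in B}p_r(x_i-z).$$
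By (E1), its $L^p$ norm is at most $C(u(t)\sqrt r)^{1-b}\le CN^{-b/100}$. H\"older's inequality gives $|P_{T-t}w_n(t)|\le CN^{-n/100}$. Hence, for $n\ge200$,
$$\alpha_n\ge\min\Big(2,\ \frac14+\min_{|k-n|\le2}\alpha_k\Big).$$
Eight iterations show that $\alpha_n=2$ for all $n\ge216$.

Next use the long window $t=TN^{-2}$. The first term of (\ref{w}) is now $O(N^{-2})$. So $\alpha_n\ge\min(\alpha_{n+1},\alpha_{n+2},1)$, and downward induction gives $\alpha_n\ge1$ for all $n\ge1$. For $n\ge3$, the function $\widetilde K_n$ involves only $w_k$ with $k\ge1$, so its contribution is $\lesssim N^{-2}$. A second downward induction gives
\begin{equation}\label{orders}
w_1(T),\ w_2(T)\lesssim N^{-1},\qquad w_n(T)\lesssim N^{-2}\quad(n\ge3).
\end{equation}

Take $n=2$ on the long window. By (\ref{orders}), only the constant term of $(1+\omega)^3$ matters. Substitute $s=zT$ and $\bar u(s)=u(T)z^{-1/2}$. Up to an error $\lesssim N^{-2}$,
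\begin{equation}\label{w2}
w_2(T;x_1,x_2)=-\frac{5-m}{2u(T)}\int_0^1z^{3/2}p_{2\sigma+2T(1-z)}(x_1-x_2)\,dz.
\end{equation}
We have $p_{2a}(0)=(4\pi a)^{-1/2}(1+O(1/a))$ and $\int_0^1z^{3/2}(1-z)^{-1/2}dz=3\pi/8$. So, with the same error,
$$w_2(T;x,x)=-\frac{3\sqrt\pi\,(5-m)}{32\,u(T)\sqrt T}.$$
This holds at every large time. By (\ref{ubar}), the same expression therefore approximates $w_2(s;x,x)$ for all $s\in[TN^{-2},T]$.

Finally take $n=1$. Again up to $\lesssim N^{-2}$,
$$w_1(T)=-\frac3{2T}\int_{TN^{-2}}^Tw_2(s;0,0)\,ds=\frac{9\sqrt\pi\,(5-m)}{64\,u(T)\sqrt T}.$$
Multiplication by $u(T)$ gives
$$\rho(T)-u(T)-\frac{9\sqrt\pi\,(5-m)}{64\sqrt T}\lesssim\frac1{N\sqrt T}.$$
This is the theorem for $D=1/2$. For general $D$ we replace $T$ by $2Dt$. The difference between $\log(2Dt)$ and $\log t$ is absorbed in the error. \eop

\subsection{Proof of Theorem \ref{structure}}

(a) Let $F\in C^1(\R^n)$ have compact support. In $\sum_x\rho_n(T;x)F(\rho(T)x)$ we may replace $\rho_n$ by $R_n$. By Proposition \ref{upper} this costs $O(u(T)\sqrt TN^{-4})=o(1)$. By (\ref{orders}), $R_n(T)/\rho(T)^n\to1$ uniformly, so the sum converges to $\int F$. Thus all factorial moment measures converge to those of the Poisson point measure, whose law they determine.

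(b) Put $f_T(x)=f(x/\sqrt T)$. The variance is
$$\rho(T)\sum_xf_T(x)^2+\sum_{x,y}\big(\rho_2(T;x,y)-\rho(T)^2\big)f_T(x)f_T(y).$$
Replacing $\rho_2$ by $R_2$ costs $O(N^{-2})$, and $R_2-\rho^2=u^2(w_2-w_1^2)$. The term $w_1^2$ and the error in (\ref{w2}) contribute $\lesssim1$, whereas the normalization $\rho(T)\sqrt T$ has order $N$. The result follows from (\ref{w2}), the central limit theorem, dominated convergence in $z$ and Plancherel's formula. \eop

\section*{Appendix}

\noindent{\bf Proposition} {\it The rules of Section 3.1 almost surely define a unique system for all times, and its law is translation invariant.}
\medskip

\pf For $\lambda=\infty$, the contacts at time $0$ are processed in the order of independent uniform marks attached to the triples. Fix $t$. The number of free paths that visit a given site during $[0,t]$ is Poisson with finite mean, so it vanishes with positive probability. By the ergodic theorem there are infinitely many unvisited sites in both directions. Between two consecutive ones there are finitely many particles, and they meet no others up to time $t$. Their reactions are determined one after another. The constructions for different $t$ agree, and they commute with translations. \eop

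\end{document}
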